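\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\M{\mathcal{M}'}
\def\G{\mathcal{G}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Var}{Var}

\title{The optimal mixing rate for analytic area-preserving flows on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast a real-analytic area-preserving flow on $\T^2$ can mix. For every such flow and every $\beta>1/2$, some smooth observable has correlations that are not $O(t^{-\beta})$, even on average. Nothing is assumed about the rotation number or the fixed points. The exponent $1/2$ is sharp: we give an explicit analytic flow whose correlations on its ergodic component are $O(t^{-1/2+\eps})$ for all $C^1$ observables.

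We also bound, from above and below, the mixing exponent of a typical flow whose return time has a power singularity of order $\gamma$. For $\gamma\geq2/3$, a range that includes the strongly degenerate Kochergin flows, the exponent is exactly $1-\gamma$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Area-preserving flows on the torus}
Let $\omega$ be a real-analytic area form on $\T^2$, and let $(\phi_t)$ be the flow of a real-analytic vector field $W$ that preserves $\omega$. The form $\eta=\omega(W,\cdot)$ is closed, so it is locally the differential of a Hamiltonian $H$. We call an invariant Borel set $\M$ of positive area an \emph{ergodic} (resp.\ \emph{mixing}) \emph{component} if the flow is ergodic (resp.\ mixing) for the normalized area $\mu$ on $\M$.

Katok \cite{Kat} showed that a flow without fixed points is not mixing. A fixed point delays nearby orbits by unequal amounts, and this shear can produce mixing. Kochergin \cite{Koc} proved this for a class of degenerate saddles. Sinai and Khanin \cite{SK} proved it for typical \emph{Arnol'd flows}, which have a non-degenerate saddle with a homoclinic loop.

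On an ergodic component, the flow is a suspension over a rotation by some $\alpha$. The return time is singular on a finite set $D$. On each side of each $a\in D$ it behaves like a negative power of $|x-a|$ times a power of $\log|x-a|$. We call the largest exponent $\gamma\in[0,1)$ that occurs the \emph{order} of the flow. Arnol'd flows have order $0$. A stopping point with Hamiltonian $v(u^2+v^2)^l$ has order $(2l-1)/(2l+1)$.

\subsection{Mixing and mixing rates}
Write
\[
\Cor_t(f,g)=\int_{\M}(f\circ\phi_t)\,g\,d\mu-\mu(f)\mu(g),
\]
and define the \emph{mixing exponent} of the flow on $\M$ by
\[
\beta^*=\sup\{\beta\geq0:\ \Cor_t(f,g)=O(t^{-\beta})\text{ for all }f,g\in C^\infty(\T^2)\}.
\]

For non-degenerate saddles the known rates are logarithmic. Upper bounds are due to Sinai--Khanin \cite{SK} and Ravotti \cite{Rav}. Lorenzo-Laguno \cite{LL} recently obtained logarithmic lower bounds along sequences of times. The same paper constructs a null set of Arnol'd flows with a correlation function that is not square-integrable.

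Degenerate saddles mix faster, and the rate of mixing is one of the problems raised by Kochergin (see \cite[Section 1]{FFK}). Fayad \cite{Fay} proved polynomial decay for rectangles, with an exponent below $1/4$. Kanigowski and Ravotti \cite{KR} proved polynomial mixing of all orders for typical Kochergin flows. For $\gamma$ close to $1$, Fayad, Forni and Kanigowski \cite{FFK} showed that suitable coboundaries have square-integrable correlations. They also pointed out that the decay is slower than $t^{-1/2}$ at the return times of the rotation. To our knowledge, $\beta^*$ has not been computed for any flow of positive order, and no bound on $\beta^*$ valid for all flows was known. The lower bound $1/t$ of \cite{BCM} concerns single-valued Hamiltonians, which have no ergodic components.

\subsection{Main results}
Our first result applies to every flow.

\begin{Main}\label{A}
Let $(\phi_t)$ be a real-analytic area-preserving flow on $\T^2$ and let $\M$ be a mixing component. For every $\beta>1/2$ there is $f\in C^\infty(\T^2)$ such that
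\begin{equation}\label{eq:slow}
\limsup_{T\to\infty}\ T^{\beta-1}\int_0^T|\Cor_t(f,f)|\,dt=\infty.
\end{equation}
In particular $\beta^*\leq1/2$.
\end{Main}

The second shows that this bound is attained.

\begin{Main}\label{B}
For every $\alpha\in(0,1)$ of Roth type there is a real-analytic area-preserving flow on $\T^2$, with rotation number $\alpha$ and a mixing component $\M$, such that
\[
|\Cor_t(f,g)|\leq C_\eps\|f\|_{C^1}\|g\|_{C^1}\,t^{-1/2+\eps}
\]
for all $\eps>0$, all $t\geq1$ and all $f,g\in C^1(\T^2)$. Hence $\beta^*=1/2$.
\end{Main}

The third concerns typical flows. Take the largest exponent to the right of the points of $D$ and the largest exponent to their left. One of these two numbers is $\gamma$, and we call the other $\gamma^-$. Put
\begin{equation}\label{eq:rho}
\rho=\frac{(1+\gamma)(2+\gamma^-)}{2(1+\gamma^-)}-1\in[\gamma/2,\gamma].
\end{equation}
Thus $\rho=\gamma/2$ if $\gamma^-=\gamma$, and $\rho=\gamma$ if $\gamma^-=0$. Condition \eqref{DC} below holds, for each $D$, for almost every $\alpha$.

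\begin{Main}\label{C}
Let $(\phi_t)$ and $\M$ be as in Theorem \ref{A}, and assume \eqref{DC}. Then
\[
\min\{\rho,\,1-\gamma\}\ \leq\ \beta^*\ \leq\ \min\{2\gamma(1-\gamma),\,1-\gamma\}.
\]
In particular $\beta^*=1-\gamma$ whenever $\gamma\geq2/3$.
\end{Main}

For example, a typical flow whose only fixed point is $v(u^2+v^2)^l$, $l\geq3$, has $\beta^*=2/(2l+1)$. The suspension versions of the theorems (Section \ref{sec:equiv}) also give the exact exponent for the flows of \cite{FFK}. They further show that the failure of square-integrability found in \cite{LL} is typical, once all smooth observables are allowed (Corollary \ref{cor:L2}).

The value $1/2$ comes from a competition between two effects of the singularity. By time $t$, orbits have been delayed by about $t^\gamma$. An oscillation of the rotation with period $L$ therefore survives until $t\approx L^{1/\gamma}$, and a stronger singularity destroys it sooner. But a stronger singularity also excites it more, with amplitude $L^{\gamma-1}$. The surviving correlation is $L^{2\gamma-2}=t^{-2\gamma(1-\gamma)}$, and $2\gamma(1-\gamma)\leq1/2$.

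The decay estimates integrate by parts across the flow, as Forni and Ulcigrai \cite{FU} and then \cite{FFK} did for coboundaries. Here we first split a general observable into Haar pieces along the flow. We then keep the small $L^2$ norms of \emph{both} pieces through the integration by parts, using the convexity of the roof. Convexity also underlies the arguments of \cite{LL,KOZ}. It was observed in \cite{FFK} that asymmetric power singularities shear more uniformly than symmetric ones. The flow of Theorem \ref{B} realizes such a singularity by placing a degenerate fixed point on a saddle loop.

Some questions remain open. We do not treat higher genus, or smooth flows with flat fixed points. The bounds of Theorem \ref{C} do not match in general when $\gamma<2/3$. The flow of Theorem \ref{B} has an island, like an Arnol'd flow, and we do not know whether $1/2$ is attained by a flow that is mixing on the whole torus.

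\subsection{Organization of the paper}
Section \ref{sec:prelim} states three theorems on suspension flows, and Section \ref{sec:red} deduces Theorems \ref{A} and \ref{C} from them. Section \ref{sec:erg} bounds ergodic integrals. The two lower bounds on correlations are proved in Sections \ref{sec:low} and \ref{sec:deep}, and the upper bound in Section \ref{sec:up}. Section \ref{sec:ex} constructs the flow of Theorem \ref{B}.

\section{Preliminaries and reduction to suspension flows}\label{sec:prelim}

\subsection{Suspension flows}
Let $D\subset\T$ be finite and non-empty, and put $d(x)=\operatorname{dist}(x,D)$. We consider roofs $\varphi\in C^2(\T\setminus D)$ with $\inf\varphi>0$ and $\int\varphi=1$ such that, for each $a\in D$ and each sign,
\begin{equation}\label{roof}
\varphi''(a\pm r)\sim c\,r^{-2-\gamma_a^\pm}|\log r|^{m}\qquad(r\to0^+).
\end{equation}
Here $c>0$, $m\in\Z_{\geq0}$ and $\gamma_a^\pm\in[0,1)$ depend on $a$ and on the sign. After reflecting $\T$ if necessary, we have $\gamma=\max_a\gamma_a^+\geq\gamma^-=\max_a\gamma_a^-$.

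Integrating \eqref{roof} shows that at $x=a\pm r$, for small $r$,
\begin{equation}\label{near}
\mp\varphi'\asymp r\varphi'',\qquad \varphi\gtrsim r^{-\gamma_a^\pm},\qquad \frac1{r|\log r|}\lesssim\frac{|\varphi'|}{\varphi}\lesssim\frac1r,\qquad 2\varphi'^2\leq\varphi\varphi''.
\end{equation}
The last inequality holds because $\varphi'^2/(\varphi\varphi'')\to\gamma_a^\pm/(1+\gamma_a^\pm)<1/2$. On all of $\T\setminus D$ we have $\varphi''\geq-C$, and for every $\gamma'>\gamma$ we have $\varphi\lesssim d^{-\gamma'}$ and $|\varphi'|\lesssim d^{-1-\gamma'}$.

The suspension flow $(\phi_t)$ moves points upward at unit speed in
\[
X=\{(x,s):0\leq s<\varphi(x)\},\qquad (x,\varphi(x))\sim(x+\alpha,0).
\]
It preserves $d\mu=dx\,ds$. We call $\{x\}\times[0,\varphi(x))$ the \emph{lap} over $x$. Observables are measured in the norm
\[
\|f\|_*=\sup|f|+\int_0^1\Var_x\big(f(x,y\varphi(x))\big)\,dy .
\]
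It is finite for smooth functions compactly supported in $\T\times(0,\inf\varphi)$, and for indicators of rectangles in this strip.

\subsection{Diophantine conditions and typicality}
Let $\alpha$ be irrational with denominators $q_n$, and let $\|\cdot\|$ be the distance to $\Z$. The \emph{type} of $\alpha$ is
\[
\tau=\limsup\frac{\log q_{n+1}}{\log q_n}\in[1,\infty].
\]
If $\tau=1$ we say that $\alpha$ is of \emph{Roth type}. In that case any $n$ consecutive points of an orbit are $O(n^{-1+\eps})$-dense. Our typicality condition is that, for each $\eps>0$,
\begin{equation}\label{DC}
\|a-a'+j\alpha\|\geq c_\eps|j|^{-1-\eps}\qquad(a,a'\in D,\ j\in\Z\setminus\{0\}).\tag{DC}
\end{equation}
By the Borel--Cantelli lemma it holds for almost every $\alpha$. It implies Roth type, and is equivalent to it when $D$ is a single point.

Write $S_nh(x)=\sum_{0\leq j<n}h(x+j\alpha)$. We use the Denjoy--Koksma inequality $|S_{q_n}h-q_n\int h|\leq\Var h$ \cite{Her}. We also use the Ostrowski expansion of a positive integer, $N=\sum_{q_n\leq N}b_nq_n$ with $0\leq b_n\leq\min\{N,q_{n+1}\}/q_n$. It has $O(1+\log N)$ terms.

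\subsection{Suspension flow equivalents of the main results}\label{sec:equiv}
In the next three theorems $\varphi$ satisfies \eqref{roof}. Put
\[
\sigma=1-\frac{1-\gamma}{\tau}\in[\gamma,1].
\]
Fix a smooth $\psi\geq0$, compactly supported in $(0,\inf\varphi)$, with $\int\psi=1$. Let $F(x,s)=\psi(s)$, so that $\mu(F)=1$.

\begin{theorem}\label{T1}
Let $\alpha$ be any irrational number and let $\beta>2\sigma(1-\sigma)$. Then some real $f\in C_c^\infty(\T\times(0,\inf\varphi))$ satisfies \eqref{eq:slow}.
\end{theorem}

\begin{theorem}\label{T2}
If $\alpha$ is of Roth type and $\gamma>1/2$, then $\Cor_t(F,F)$ is not $O(t^{-\beta})$ for any $\beta>1-\gamma$.
\end{theorem}

\begin{theorem}\label{T3}
If \eqref{DC} holds, then for all $\eps>0$ and $t\geq1$,
\[
|\Cor_t(f,g)|\leq C_\eps\|f\|_*\|g\|_*\,t^{-\min\{\rho,1-\gamma\}+\eps}.
\]
\end{theorem}

Theorem \ref{T1} with $\beta=1/2$ and the Cauchy--Schwarz inequality give the following.

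\begin{corollary}\label{cor:L2}
If $\alpha$ is of Roth type and $\gamma\neq1/2$, then $\int_0^\infty|\Cor_t(f,f)|^2dt=\infty$ for some $f\in C_c^\infty(\T\times(0,\inf\varphi))$.
\end{corollary}

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $U_tf=f\circ\phi_t$ and $I_tf=\int_0^tU_sf\,ds$. Constants in $\lesssim$ may depend on $\varphi$, $\alpha$, $\psi$ and on exponents that have been fixed.

For a unitary group $(V_s)$ put
\[
A_L=\frac1L\int_0^LV_s\,ds,\qquad \Delta_L=\tfrac12(I-V_L)A_L .
\]
Since $A_{2L}=\frac12(I+V_L)A_L$, we have $A_L^*A_L=A_{2L}^*A_{2L}+\Delta_L^*\Delta_L$. Hence, for $T$ a power of $2$,
\begin{equation}\label{haar}
I=(I-A_1^*A_1)+\sum_{L=1,2,4,\dots,T/2}\Delta_L^*\Delta_L+A_T^*A_T .
\end{equation}
Except in Section \ref{sec:low}, we take $V_s=U_s$.

\section{Reduction of Theorems \ref{A} and \ref{C} to suspension flows}\label{sec:red}

We use two facts from real-analytic geometry.
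\begin{itemize}
\item If a globally subanalytic function $h(\xi,w)$ is integrable in $w$ for each $\xi$, then $\int h(\xi,w)\,dw$ is \emph{constructible}. That is, it is a finite sum of products of globally subanalytic functions of $\xi$ and of logarithms of such functions (\cite{CLR}, \cite[Theorem 1.3]{CM}).
\item Constructible functions are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. In a definable family of functions of one variable, each function is continuous and monotone on each of a uniformly bounded number of intervals \cite{DM}.
\end{itemize}
Asymptotics of passage times near analytic saddles are also derived in \cite{KOZ}, by resolution of singularities.

\begin{proposition}\label{prop:red}
Let $\M$ be an ergodic component of a real-analytic area-preserving flow on $\T^2$. After a linear rescaling of time, the flow on $\M$ is isomorphic, through a map $\Phi:X\to\M$, to a suspension over an irrational rotation. The roof either is analytic on $\T$ or satisfies \eqref{roof}. Moreover:
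\begin{enumerate}
\item every function in $C_c^\infty(\T\times(0,\inf\varphi))$ equals $f\circ\Phi$ for some $f\in C^\infty(\T^2)$;
\item $\|f\circ\Phi\|_*\lesssim\|f\|_{C^1}$ for all $f\in C^1(\T^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Almost every point of $\M$ is recurrent, and is neither fixed nor periodic. Pick such a point in the support of $\mu$. Its orbit is crossed by a simple closed transversal $\Sigma$ \cite{NZ}, which we may take analytic by approximation. The union of the orbits meeting $\Sigma$ is open and invariant, so it has full $\mu$-measure.

The flux $\int_\Sigma\eta$ is non-zero, so $\Sigma$ does not separate $\T^2$. Rescale $\omega$ so that the flux is $1$. Cutting along $\Sigma$ gives an annulus on which $\eta=dH$, with $H$ taking values in $\T$. On each boundary circle $H$ is a diffeomorphism, and the two resulting parametrizations of $\Sigma$ differ by a constant $\alpha$. If $x$ is not one of the finitely many critical values of $H$, then $H^{-1}(x)$ is a compact $1$-manifold with two boundary points. It therefore contains an orbit arc $\Gamma_x$ crossing the annulus.

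So the return map to $\Sigma$ is the rotation by $\alpha$, which is irrational because the orbits are not periodic. Let $\varphi$ be the return time and let $\Phi(x,s)=\phi_s(x)$. In these coordinates the area is $dx\,ds$. The suspension is ergodic, so $\Phi(X)=\M$ up to a null set. Rescaling time gives $\int\varphi=1$. The map $\Phi$ embeds $\T\times(0,\inf\varphi)$ in $\T^2$, which proves (1).

Let $D$ be the finite set of points of $\Sigma$ that never return. Then $\varphi$ is analytic off $D$ and tends to $\infty$ on both sides of each point of $D$. The arcs $\Gamma_x$, and their initial subarcs, are connected components of the fibres of globally subanalytic families. Hence they form such families themselves. The travel time along an arc is the integral of $1/|W|$ with respect to length, so it is constructible. A globally subanalytic germ in one variable is a convergent Puiseux series. Therefore
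\[
\varphi(a\pm r)=\sum_{i=0}^{M}P_i(r)|\log r|^i
\]
for small $r$, with convergent Puiseux series $P_i$. Since $\varphi$ is unbounded and integrable, the leading term is $c\,r^{-\gamma_a^\pm}|\log r|^{m}$ with $c>0$, $0\leq\gamma_a^\pm<1$ and $(\gamma_a^\pm,m)\neq(0,0)$. Differentiating termwise gives \eqref{roof}, with $m$ lowered by one when $\gamma_a^\pm=0$.

Finally, view $(x,y)\mapsto\Phi(x,y\varphi(x))$ as a map into $[0,1)^2$. It is definable, because its graph is described by travel times. For each $y$, its coordinates are thus monotone in $x$ on a uniformly bounded number of intervals. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
A suspension over a rotation under an analytic roof is not mixing \cite{Kat}, so \eqref{roof} holds. Since $2\sigma(1-\sigma)\leq1/2$, Theorem \ref{A} follows from Theorem \ref{T1} and (1). Under \eqref{DC} we have $\sigma=\gamma$. The upper bound in Theorem \ref{C} then follows from Theorem \ref{T1} if $\gamma\leq1/2$, and from Theorem \ref{T2} if $\gamma>1/2$. The lower bound follows from Theorem \ref{T3} and (2). If $\gamma\geq2/3$, then $\rho\geq\gamma/2\geq1-\gamma$.
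\end{proof}

\section{Bounds on ergodic integrals}\label{sec:erg}

In this section $\|f\|_*\leq1$ and $\mu(f)=0$.

\begin{lemma}\label{lem:tail}
Let $\gamma<\gamma'<1$ and let $q$ be a denominator of $\alpha$. Then $\mu(|I_qf|>\lambda)\lesssim q\lambda^{-1/\gamma'}$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
It is enough to bound $\mu(|I_qf|>C\lambda)$ for some constant $C$ and for $q^{\gamma'}\leq\lambda\leq q$. Put $\delta=\lambda^{-1/\gamma'}\leq1/q$. Let $\tilde f(x)$ be the integral of $f$ over the lap above $x$. Let $\varphi_\delta$ and $\tilde f_\delta$ be the products of $\varphi$ and $\tilde f$ with $\one_{\{d\geq\delta\}}$. Both have supremum and variation $O(\lambda)$, and their means are within $O(\delta\lambda)$ of $1$ and $0$ respectively. By Denjoy--Koksma,
\begin{equation}\label{DK}
|S_q\varphi_\delta-q|+|S_q\tilde f_\delta|\lesssim\lambda .
\end{equation}
In particular $S_q\varphi_\delta\leq C'q$.

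Discard the points whose orbit meets a lap with $d<\delta$ during the time $[0,C'q]$. Their measure is at most $\int_{d<\delta}(\varphi+C'q)\,dx\lesssim q\delta$. For any other point $(x,s)$, the first $q$ laps all have $d\geq\delta$. By \eqref{DK} their total duration is $q+O(\lambda)$. Hence $I_qf(x,s)=S_q\tilde f_\delta(x)+O(\lambda)=O(\lambda)$.
\end{proof}

Let $\kappa=\min\{1,\,1/\gamma-1\}$, with $\kappa=1$ if $\gamma=0$.

\begin{lemma}\label{lem:mom}
Let $t\geq1$.
\begin{enumerate}
\item If $\sigma<\sigma'<1$, or if $\sigma'=1$, then $\|I_tf\|_{L^{1/\sigma'}}\lesssim t^{\sigma'}$.
\item If $\alpha$ is of Roth type, then $\|I_tf\|_2^2\lesssim t^{2-\kappa+\eps}$ for each $\eps>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm $\|I_tf\|_p$ is subadditive in $t$. The Ostrowski expansion of $\lfloor t\rfloor$ therefore gives
\[
\|I_tf\|_p\leq1+\sum_{q_n\leq t}\frac{\min\{t,q_{n+1}\}}{q_n}\|I_{q_n}f\|_p .
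\]

(1) The case $\sigma'=1$ is trivial. Otherwise $\tau<\infty$, and we choose $\gamma'>\gamma$ and $\tau'>\tau$ with $\sigma'':=1-(1-\gamma')/\tau'<\sigma'$. Then $p=1/\sigma'<1/\gamma'$, so Lemma \ref{lem:tail} gives $\|I_{q_n}f\|_p\lesssim q_n^{\gamma'}$. Since $q_{n+1}\lesssim q_n^{\tau'}$, each term of the sum is $O(t^{\sigma''})$.

(2) For $\max\{\gamma,1/2\}<\gamma'<1$, Lemma \ref{lem:tail} and the bound $|I_qf|\leq q$ give $\|I_qf\|_2^2\lesssim q^{3-1/\gamma'}$. This exponent tends to $2-\kappa$ as $\gamma'$ decreases to $\max\{\gamma,1/2\}$. Also $q_{n+1}/q_n\lesssim q_n^\eps$ for every $\eps>0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{sec:low}

We show that fast mixing makes the resonant Fourier coefficients of $\varphi$ small. The singularity forces them to be large.

\subsection{Fourier coefficients of the roof}

\begin{lemma}\label{lem:fourier}
For all large integers $q$, we have $\sum_{j\neq0}|j|^{-3}|\hat\varphi(jq)|\gtrsim q^{\gamma-1}$.
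\end{lemma}

\begin{proof}
Some arc of $\T$ of length $1/(2|D|)$ avoids the finite set $qD$. Let $\chi\geq0$ be a translate of a fixed smooth bump function, supported in this arc. Then $\chi(qx)$ vanishes near $D$. If $\gamma_a^+=\gamma$, one of the bumps of $\chi(qx)$ lies in $(a,a+1/q)$, where $\varphi''\gtrsim q^{2+\gamma}$. Elsewhere $\varphi''\geq-C$. Therefore
\[
q^{\gamma-1}\lesssim q^{-2}\int\varphi''(x)\chi(qx)\,dx=\int\varphi(x)\chi''(qx)\,dx=\sum_{j\neq0}\widehat{\chi''}(-j)\,\hat\varphi(jq),
\]
and $|\widehat{\chi''}(j)|\lesssim|j|^{-3}$.
\end{proof}

\subsection{Approximate eigenfunctions}
Let $k\neq0$, and choose $\theta\equiv k\alpha\pmod1$ with $|\theta|=\|k\alpha\|$. Put
\[
E(x,s)=e\Big(kx+\theta\int_0^s\psi\Big),\qquad F_0=F-1,\qquad V_t=e(-\theta t)U_t .
\]
The function $E$ respects the identification at the roof, and $V_tE=e(\theta I_tF_0)E$. Let $\sigma'$ be as in Lemma \ref{lem:mom}(1), and let $p=\min\{2,1/\sigma'\}$. We have $|e(x)-1|^2\lesssim\min\{1,|x|^p\}$. Hence, for $L\geq1$,
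\begin{equation}\label{coh}
\sup_{|t|\leq L}\|V_tE-E\|_2\lesssim\min\{1,|\theta|L^{\sigma'}\}^{p/2},\qquad \sup_{|t|\leq1}\|V_tE-E\|_2\lesssim|\theta| .
\end{equation}

The integral of $F\bar E$ over the lap above $x$ is a constant multiple of $e(-kx)$. The integral of $\bar E$ over this lap is $e(-kx)(e(-\theta)\varphi(x)+c_\theta)$, with $c_\theta$ independent of $x$. It follows that
\begin{equation}\label{pair}
|\langle F_0,E\rangle|=|\hat\varphi(k)| .
\end{equation}

\subsection{Lower bounds on the correlations}
Since $2\sigma(1-\sigma)\leq1/2$, we may assume $\beta<1$. Suppose that \eqref{eq:slow} fails for every real $f\in C_c^\infty(\T\times(0,\inf\varphi))$. Form $A_L$ and $\Delta_L$ from the group $(V_t)$. Then, uniformly in $\theta$ and in $L\geq1$,
\begin{equation}\label{tw}
\|A_L(f-\mu(f))\|_2^2\leq\frac2L\int_0^L|\Cor_t(f,f)|\,dt\leq C_fL^{-\beta}.
\end{equation}

\emph{Case $\sigma>0$.} Insert \eqref{haar} in \eqref{pair} and let $T\to\infty$. We have $\|\Delta_LF_0\|_2\leq\|A_LF_0\|_2$ and $\|\Delta_LE\|_2\leq\|V_LE-E\|_2$. So \eqref{coh} and \eqref{tw} give
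\[
|\hat\varphi(k)|\lesssim|\theta|+\sum_{L=1,2,4,\dots}L^{-\beta/2}\min\{1,|\theta|L^{\sigma'}\}^{p/2}.
\]
The terms with $L\leq|\theta|^{-1/\sigma'}$ form a geometric progression, running from $|\theta|^{p/2}$ to about $|\theta|^{\beta/(2\sigma')}$. The remaining terms sum to $O(|\theta|^{\beta/(2\sigma')})$. Note that $p/2\geq\min\{1,\beta/(2\sigma')\}$. Letting $\sigma'\to\sigma$, we obtain
\[
|\hat\varphi(k)|\lesssim\|k\alpha\|^{\nu}\qquad\text{for every }0<\nu<\min\{1,\beta/(2\sigma)\}.
\]
Since $\|jq_n\alpha\|\leq|j|/q_{n+1}$, Lemma \ref{lem:fourier} now gives $q_n^{\gamma-1}\lesssim q_{n+1}^{-\nu}$. Thus $\nu\leq(1-\gamma)/\tau=1-\sigma$. As $1-\sigma<1$, this forces $\beta\leq2\sigma(1-\sigma)$, a contradiction.

\emph{Case $\sigma=0$.} Consider the Fr\'echet space of complex smooth functions with mean zero and support in $\T\times\operatorname{supp}\psi$. By \eqref{tw} and the uniform boundedness principle, there is $r\geq1$ such that
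\[
\|A_Lf\|_2\lesssim\|f\|_{C^r}L^{-\beta/2}
\]
on this space, uniformly in $\theta$ and $L\geq 1$. The function $FE$ belongs to the space, and $\|FE\|_{C^r}\lesssim|k|^r$. For $0<\sigma'\leq1/2$, \eqref{coh} gives
\[
1=\langle FE,E\rangle=\langle A_L(FE),A_LE\rangle+\langle FE,(I-A_L^*A_L)E\rangle\lesssim|k|^rL^{-\beta/2}+|\theta|L^{\sigma'}.
\]
Take $k=q_n$, so that $|\theta|\leq1/k$. With $L=k^{4r/\beta}$ and $\sigma'=\beta/(8r)$, the right side tends to $0$. This is a contradiction. \qed

\section{Proof of Theorem \ref{T2}}\label{sec:deep}

When $\gamma>1/2$, a larger correlation is produced by the points that are caught by the singularity twice, $q_n$ laps apart.

Fix a small $\nu>0$, let $N=q_n$ be large, and put $L=N^{\gamma+\nu}$ and $\delta=N^{-1+\nu}$. Then $L\delta\leq1$. In this section $A\lessapprox B$ means that $A\lesssim N^\eps B$ for every $\eps>0$. Let $\D$ be the union of the laps with $d<\delta$, so that $\mu(\D)\lessapprox\delta^{1-\gamma}$. Write
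\[
1-F=\one_\D+G .
\]

\emph{The function $G$.} The integral of $|G|$ over any lap is $\lessapprox\delta^{-\gamma}$. The integral of $G$ over the lap above $x$ is $\varphi_\delta(x)-1$, where $\varphi_\delta=\varphi\one_{\{d\geq\delta\}}$. This function of $x$ has variation $\lessapprox\delta^{-\gamma}$ and mean $-\mu(\D)$. Denjoy--Koksma and the Ostrowski expansion give
\[
\|I_LG\|_\infty\lessapprox\delta^{-\gamma}+L\delta^{1-\gamma}\lesssim\delta^{-\gamma}.
\]
Moreover $\|G\|_*\lesssim1$ and $L|\mu(G)|\lessapprox L^\gamma$. So Lemma \ref{lem:mom}(1) gives $\int|I_LG|^{1/\sigma'}d\mu\lesssim L$ for each $\sigma'\in(\gamma,1)$. Interpolating between the two bounds, we get $\|I_LG\|_2^2\lessapprox L\delta^{1-2\gamma}$. Hence
\begin{equation}\label{err}
\|A_LG\|_2^2+\mu(\D)\|A_LG\|_\infty\lessapprox\delta^{1-2\gamma}/L .
\end{equation}

\emph{The function $\one_\D$.} Let $\gamma_a^+=\gamma$ and $J=[a+2/N,a+3/N]$. For each $a'\in D$ the points $a'-j\alpha$, $0\leq j<N$, are $1/(2N)$-separated. So, for a small constant $c$, at least half of the points $x\in J$ satisfy $d(x+j\alpha)\geq c/N$ for $0\leq j<N$. For these $x$, Denjoy--Koksma gives $|S_N\varphi(x)-N|\lessapprox N^\gamma$.

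The laps over $x$ and over $x+N\alpha\in[a+1/N,a+4/N]$ both lie in $\D$. Their durations are $\gtrsim N^\gamma$ and $\lessapprox N^\gamma$. Thus each point of the first lap spends time $\gtrsim N^\gamma$ in $\D$ during $[N-L/2,N+L/2]$. It follows that
\[
\langle U_NA_L\one_\D,A_L\one_\D\rangle=\frac1L\int_{-L}^L\Big(1-\frac{|s|}L\Big)\mu(\D\cap\phi_{-N-s}\D)\,ds\gtrsim\frac{N^{2\gamma-1}}L .
\]

This exceeds the bound \eqref{err} by the factor $N^{\nu(2\gamma-1)}$. Expanding $1-F=\one_\D+G$, we conclude that
\[
\frac1L\int_{-L}^L\Big(1-\frac{|s|}L\Big)\Cor_{N+s}(F,F)\,ds=\langle U_NA_L(1-F),A_L(1-F)\rangle\gtrsim N^{\gamma-1-\nu}.
\]
Since $\nu$ is arbitrarily small, the theorem follows. \qed

\section{Proof of Theorem \ref{T3}}\label{sec:up}

We cut the observables into Haar pieces of time scale $L\leq t^\gamma$. Each piece is a derivative along the flow, and the shear converts it into a derivative across the flow, which we integrate by parts.

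\subsection{Notation and first steps}
The case $\gamma=0$ is trivial, so assume $\gamma>0$. Fix a small $\eps>0$, let $t$ be large, and put $R=t^\gamma$. From now on $A\lessapprox B$ means $A\lesssim t^{C\eps}B$, where $C$ depends only on $\varphi$. We will use that $R^{1+\kappa}\leq t$, so that
\begin{equation}\label{Rk}
R\leq tL^{-\kappa}\qquad(1\leq L\leq R).
\end{equation}

We replace the vertical coordinate by the fraction $y$ of the lap that has been traversed. Then $X$ is the quotient of $\T\times\R$ by $(x,y+1)\sim(x+\alpha,y)$. For $0\leq y<1$ we have $d\mu=\varphi(x)\,dx\,dy$, and the generator of the flow is $W=\varphi^{-1}\partial_y$. Let $Y=\partial_x$. Regard $\varphi$ and $b=\varphi'/\varphi$ as functions on $X$ that are constant on laps, and put
\[
B_s=I_s(b),\qquad Q_s=I_s(\varphi''/\varphi).
\]
We have $\phi_s(x,y)=(x,y_s)$, where $\int_y^{y_s}\varphi(x+\lfloor r\rfloor\alpha)\,dr=s$. Differentiating in $x$ gives $\partial_xy_s=-B_s/(\varphi\circ\phi_s)$. So, for locally Lipschitz $u$, almost everywhere,
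\begin{equation}\label{comm}
Y(u\circ\phi_s)=(Yu)\circ\phi_s-B_s\,(Wu)\circ\phi_s,\qquad YB_s=Q_s-B_s\,b\circ\phi_s .
\end{equation}

Let $\delta_0=t^{-1-2/(1-\gamma)}$ and $m=\lceil3t/\inf\varphi\rceil+1$. For $i=1,2,3$, let $\G_i$ be the union of the laps over
\[
\{x:\ d(x+j\alpha)\geq\delta_0\text{ for }|j|\leq im\}.
\]
Orbits starting in $\G_1$ keep $d\geq\delta_0$ for times $|s|\leq3t$. Also $\phi_t\G_2\subset\G_1$, and
\begin{equation}\label{bad}
\mu(X\setminus\G_2)\lesssim(t\delta_0)^{(1-\gamma)/2}=1/t .
\end{equation}

By \eqref{DC}, the points $a+j\alpha$ with $a\in D$ and $|j|\leq3m$ are $3t^{-1-\eps}$-separated. So the base of $\G_i$ consists of intervals of length at least $t^{-1-\eps}$, with endpoints $a\pm\delta_0+j\alpha$, $|j|\leq im$. Call a lap \emph{deep} if $d<t^{-1-\eps}$. An orbit segment of duration $t$ meets at most one deep lap. A lap that is not deep has duration at most $t^{\gamma+2\eps}$.

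Let $R_1=t^{\gamma+4\eps}$. Let $\Omega$ be the set of points that lie in a lap with $d\geq\delta_0$, within time $R_1$ of one of its ends. Since $|b|\lesssim1/d$,
\begin{equation}\label{Om}
\int_\Omega|b|\,d\mu\lesssim R_1\log t\lessapprox R .
\end{equation}

\subsection{Bounds on the shear}

\begin{lemma}\label{lem:shear}
For $1\leq L\leq R$ there is a number $K\gtrapprox\min\{tR,\ L^{1/2}t^{1+\rho}\}$ with the following property. Let $z\in\G_1$, choose a sign, and put $z'=\phi_{\pm t}z$, $B=\pm B_{\pm t}(z)$ and $Q=\pm Q_{\pm t}(z)$. Then:
\begin{enumerate}
\item $Q\geq0$;
\item if $z'\notin\Omega$, then $|B\,b(z')|\leq\frac23Q$;
\item if $|B|\leq K$, then $K^2\leq LQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
We take $K=t^{-C'\eps}\min\{tR,L^{1/2}t^{1+\rho}\}$, with $C'$ large in terms of $\varphi$. Suppose the segment from $z$ to $z'$ meets the laps over $x_1,\dots,x_n$ and traverses the fraction $w_j$ of the $j$-th one. Thus $w_j=1$ for $1<j<n$, and
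\[
t=\sum w_j\varphi(x_j),\qquad B=\sum w_j\varphi'(x_j),\qquad Q=\sum w_j\varphi''(x_j)\geq\sum w_j|\varphi''(x_j)|-O(t).
\]
Among the laps that are not deep, the $i$-th closest to $D$ has $d\gtrsim it^{-1-\eps}$. These laps therefore contribute at most $t^{1+\gamma+3\eps}$ to $\sum|\varphi'(x_j)|$. They contribute at most $t^{1+\gamma^-+3\eps}$ to $\sum\max\{\varphi'(x_j),0\}$.

\emph{Case 1: the segment spends a time $s\geq R_1$ in a deep lap.} Let $b_0$ be the value of $b$ on that lap. By \eqref{near}, $s|b_0|\gtrsim t^{1+\gamma+5\eps}/\log t$. Hence $B=(1+o(1))sb_0$, and $|B|>K$. The last inequality in \eqref{near} gives
\[
Q\geq2sb_0^2-O(t)\geq\tfrac32|Bb_0| .
\]
This proves (1) and (3). If $z'\notin\Omega$, then $z'$ lies in a deep lap, more than $R_1$ from both ends. We are then in this case with $b_0=b(z')$, which proves (2).

\emph{Case 2: otherwise.} With $\gamma'=\gamma+\eps$ we have
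\[
t-R_1\lesssim\sum_{i\leq n}(it^{-1-\eps})^{-\gamma'}\lesssim t^{(1+\eps)\gamma'}n^{1-\gamma'},
\]
so $n\gtrapprox t$. Let $\gamma_a^+=\gamma$. Since $\alpha$ is of Roth type, some $x_j$ with $1<j<n$ lies to the right of $a$, at distance $\lessapprox1/t$. Hence $Q\gtrapprox t^{2+\gamma}$, which gives (1). It also gives (3) if $\gamma^-=\gamma$, because then $2+\gamma=2+2\rho$.

Now let $\gamma^-<\gamma$ and $|B|\leq K$. The same lap shows that the negative terms of $B$ have total size $\gtrapprox t^{1+\gamma}$. For $C'$ large this is at least $2K$, so the positive terms also have total size $\gtrapprox t^{1+\gamma}$. For small $\eps$, at least half of it must come from the deep lap. Say this lap lies over $x_j$. Then $x_j$ is to the left of a point of $D$, and
\[
d(x_j)^{-1-\gamma^-}\gtrapprox w_j\varphi'(x_j)\gtrapprox t^{1+\gamma}.
\]
By \eqref{near},
\[
Q\gtrsim\frac{w_j\varphi'(x_j)}{d(x_j)}\gtrapprox t^{(1+\gamma)\left(1+\frac1{1+\gamma^-}\right)}=t^{2+2\rho},
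\]
which gives (3).
\end{proof}

\subsection{Regular functions}
Let $1\leq L\leq R$. Call a real function $w$ on $X$ \emph{$L$-regular} if:
\begin{enumerate}
\item[(a)] $|w|\lesssim1$, and $w=0$ on $\G_1\setminus\Omega$;
\item[(b)] $\|w\|_2^2\lessapprox L^{-\kappa}$;
\item[(c)] $w$ is Lipschitz in $x$ on each base interval of $\G_1$, and $\int_{\G_1}|Yw|\,d\mu\lessapprox R$.
\end{enumerate}
By (a) and \eqref{Om} we also have $\int_{\G_1}|bw|\,d\mu\lessapprox R$.

The boundary terms in our integrations by parts are controlled by
\[
\B_i(w)=\sum_{a\in D}\sum_{\pm}\sum_{|j|\leq im}\int_0^1(w\varphi)(a\pm\delta_0+j\alpha,y)\,dy .
\]
This is the time integral of $w$ along $2|D|$ orbit segments. Consequently $\B_2(w\circ\phi_t)\leq\B_3(w)$ for $w\geq0$.

Let $w$ be $L$-regular. On each base interval $J$ of $\G_3$, apply the inequality $\sup_J|h|\leq|J|^{-1}\int_J|h|+\int_J|h'|$ to $h=w^2\varphi$, and then integrate in $y$. By \eqref{Rk},
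\begin{equation}\label{trace}
\B_3(w^2)\lessapprox t\|w\|_2^2+R\lessapprox tL^{-\kappa}.
\end{equation}
Let $\Theta$ be bounded, and Lipschitz in $x$ on the base intervals of $\G_i$. Since $Y(w\varphi)=(Yw+bw)\varphi$, integration by parts gives
\begin{equation}\label{ibp}
\Big|\int_{\G_i}w\,Y\Theta\,d\mu\Big|\lessapprox\B_i(|w\Theta|)+R\sup|\Theta| .
\end{equation}
The same holds with $w^2$ in place of $w$.

In the next two statements $K$ is given by Lemma \ref{lem:shear}. The first says that the $L^2$ mass of a regular function cannot concentrate where the shear is weak.

\begin{lemma}\label{lem:arctan}
If $w$ is $L$-regular then, for both signs,
\[
\int_{\G_1}\frac{|Q_{\pm t}|}{B_{\pm t}^2+K^2}\,w^2\,d\mu\lessapprox\frac{tL^{-\kappa}}K .
\]
\end{lemma}

\begin{proof}
By \eqref{comm} and Lemma \ref{lem:shear}(1),(2), on $\G_1$ we have
\[
\pm YB_{\pm t}\geq\tfrac13|Q_{\pm t}|-|B_{\pm t}|\,(|b|\one_\Omega)\circ\phi_{\pm t}.
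\]
Therefore
\[
\frac{|Q_{\pm t}|}{3(B_{\pm t}^2+K^2)}\leq\pm\frac1K\,Y\Big(\arctan\frac{B_{\pm t}}K\Big)+\frac1K(|b|\one_\Omega)\circ\phi_{\pm t}.
\]
Multiply by $w^2$ and integrate. The first term is bounded by \eqref{ibp} and \eqref{trace}, and the second by \eqref{Om}. Then use \eqref{Rk}.
\end{proof}

\begin{proposition}\label{prop:main}
Let $u$ be locally Lipschitz near $\G_1$. Suppose that $u$, $u_1=L\,Wu$ and $v$ are $L$-regular. Then
\[
|\langle U_tu_1,v\rangle|\lessapprox R^{-\kappa}+t^{-\rho}.
\]
\end{proposition}

\begin{proof}
By \eqref{bad} it is enough to integrate over $\G_2$. Write $B=B_t$ and $Q=Q_t$. Fix a smooth function $h_0$ on $\R$ that equals $1/x$ for $|x|\geq1$, and put $h(B)=K^{-1}h_0(B/K)$. Then
\[
|h|+|Bh'|\lesssim\frac1K,\qquad|h'|\lesssim\frac1{B^2+K^2},\qquad|1-Bh|\lesssim\one_{\{|B|\leq K\}}\leq\frac{2LQ}{B^2+K^2},
\]
where the last step is Lemma \ref{lem:shear}(3). By \eqref{comm},
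\begin{align*}
u_1\circ\phi_t={}&L\big[h(B)\,(Yu)\circ\phi_t-Bh'(B)\,(bu)\circ\phi_t\big]\\
&-L\,Y\big(h(B)\,u\circ\phi_t\big)\\
&+(1-Bh(B))\,u_1\circ\phi_t+L\,h'(B)\,Q\,u\circ\phi_t .
\end{align*}
We multiply each line by $v$ and integrate over $\G_2$.

The first line contributes $\lessapprox LR/K$, because $u$ is regular and $\phi_t\G_2\subset\G_1$.

By \eqref{ibp} and \eqref{trace}, the second line contributes
\[
\lessapprox\frac LK\big(\B_2(v^2)+\B_3(u^2)+R\big)\lessapprox\frac LK\,tL^{-\kappa}.
\]

The third line contributes at most a constant times
\[
L\int_{\G_2}\frac Q{B^2+K^2}\big(v^2+(u^2+u_1^2)\circ\phi_t\big)\,d\mu .
\]
Apply Lemma \ref{lem:arctan} with the sign $+$ to $v$. For $u$ and $u_1$, change variables by $\phi_t$ and apply it with the sign $-$, using $B_t=-B_{-t}\circ\phi_t$ and $Q_t=-Q_{-t}\circ\phi_t$. The contribution is again $\lessapprox(L/K)\,tL^{-\kappa}$.

By \eqref{Rk} and the lower bound on $K$, the total is
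\[
\lessapprox\frac{tL^{1-\kappa}}K\lessapprox\frac{L^{1-\kappa}}R+L^{1/2-\kappa}t^{-\rho}\lesssim R^{-\kappa}+t^{-\rho}.
\]
In the last step we used $1\leq L\leq R$, $\kappa\leq1$ and $R^{1/2}\leq t^\rho$.
\end{proof}

\subsection{Computation of the correlations}
Let $f,g$ be real with $\|f\|_*,\|g\|_*\lesssim1$. Mollifying in $(x,y)$ does not increase these norms. By dominated convergence, we may therefore assume that $f$ and $g$ are smooth on $\T\times[0,1]$. We may also assume that they have mean zero.

Let $\chi$ be a fixed smooth increasing function that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Put $f^\flat=\chi(t\,d(x))f$, and define $g^\flat$ in the same way. Then $\|f^\flat\|_*\lesssim1$ and $\|f-f^\flat\|_1\lessapprox R/t$. With Lemma \ref{lem:mom}(2) and \eqref{Rk}, this gives
\begin{equation}\label{flat}
\Cor_t(f,g)=\langle U_tf^\flat,g^\flat\rangle+O(t^{C\eps}R/t),\qquad\|A_Lf^\flat\|_2^2\lessapprox L^{-\kappa}\quad(1\leq L\leq R).
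\end{equation}
Since $\varphi\lessapprox R$ on the support of $f^\flat$, we have $\int|Yf^\flat|\,d\mu\lessapprox R$. So $f^\flat$ is $1$-regular, and so is $g^\flat$.

\begin{lemma}\label{lem:conv}
Let $k$ be a piecewise smooth function on $\R$, supported in $[-2L,2L]$, with total variation $O(1/L)$. Then $w=\int k(s)U_sf^\flat\,ds$ is locally Lipschitz near $\G_1$ and satisfies (a) and (c).
\end{lemma}

\begin{proof}
The laps supporting $f^\flat$ are not deep. So any point with $d\geq\delta_0$ that is within time $2L$ of this support lies in $\Omega$. This gives (a). Change variables in the integral from $s$ to $y_s$ and differentiate in $x$. We get
\[
Yw=\int k(s)\,U_s(Yf^\flat+bf^\flat)\,ds+\int B_s\,U_sf^\flat\,dk(s).
\]
Both $Yw$ and $Ww=-\int U_sf^\flat\,dk(s)$ are locally bounded near $\G_1$. If $z\in\G_1$, $|s|\leq2L$ and $f^\flat(\phi_sz)\neq0$, then the segment from $z$ to $\phi_sz$ lies in $\Omega$. Hence on $\G_1$
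\[
|Yw|\lesssim\frac1L\int_{-2L}^{2L}U_s\big(|Yf^\flat|+|b|\one_\Omega\big)\,ds,
\]
and (c) follows from \eqref{Om}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $T\in(R/2,R]$ be a power of $2$. By \eqref{haar},
\[
\langle U_tf^\flat,g^\flat\rangle=\langle U_t(I-A_1^*A_1)f^\flat,g^\flat\rangle+\sum_{L=1,2,4,\dots,T/2}\langle U_t\Delta_Lf^\flat,\Delta_Lg^\flat\rangle+\langle U_tA_Tf^\flat,A_Tg^\flat\rangle .
\]
The last term is $\lessapprox R^{-\kappa}$ by \eqref{flat}.

For the terms of the sum, note that $\Delta_Lf^\flat=L\,Wu$ with $u=-\frac12A_L^2f^\flat$. The functions $u$, $\Delta_Lf^\flat$ and $\Delta_Lg^\flat$ are $L$-regular by Lemma \ref{lem:conv} and \eqref{flat}.

For the first term, $(I-A_1^*A_1)f^\flat=Wu$ with
\[
u=-\frac12\int_{-1}^1\operatorname{sgn}(s)(1-|s|)^2\,U_sf^\flat\,ds .
\]
Here $u$, $Wu$ and $g^\flat$ are $1$-regular.

Proposition \ref{prop:main} thus applies to each of these $O(\log t)$ terms. With \eqref{flat} and \eqref{Rk} we obtain
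\[
|\Cor_t(f,g)|\lessapprox R^{-\kappa}+t^{-\rho}.
\]
Finally $R^{-\kappa}=t^{-\min\{\gamma,1-\gamma\}}$ and $\rho\leq\gamma$, and $\eps$ is arbitrarily small.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:ex}

We construct an analytic flow with a single singular point in the base, with $\gamma=1/2$ and $\gamma^-=0$. It has a non-degenerate saddle with a loop, and a degenerate fixed point on the loop. One of the two sectors of the degenerate point lies inside the island.

\subsection{The Hamiltonian}
For $0<p<1$ put
\[
P(u)=\frac2p\int_0^u\sin^2(\pi w)\,(p+\sin2\pi w)\,dw .
\]
Then $P(u+1)=P(u)+1$, and $P(u)\sim\frac{2\pi^2}3u^3$ at $0$. Modulo $1$, the other critical points of $P$ are a non-degenerate maximum $u_0$ and a non-degenerate minimum $u_1$, with $-\frac12<u_0<u_1<0$. The value $P(u_0)$ is positive for $p$ near $0$ and negative for $p$ near $1$. Fix $p$ with $P(u_0)=0$. Then $P<0$ on $(u_0,0)$.

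Write $\zeta=\sin^2\pi v$. For a large constant $M$, let
\[
H(u,v)=P(u)+\zeta^3\big(M+u-P(u)\big)+\frac{\zeta\sin^4\pi u}{10}+\frac{16\alpha}5\int_0^v\sin^6(\pi w)\,dw .
\]
We have $H(u+1,v)=H(u,v)+1$ and $H(u,v+1)=H(u,v)+\alpha$. So $H$ defines an analytic flow on $\T^2$ that preserves $du\wedge dv$.

\subsection{The ergodic component}
The derivative $\partial_uH$ does not depend on $M$, and it is at least $1-\pi/5$ where $\zeta=1$. So there is $v_0<1/2$, independent of $M$, such that $\partial_uH>0$ for $v_0\leq|v|\leq1/2$. Next,
\[
\partial_vH=\zeta'(v)\Big(3\zeta^2\big(M+u-P(u)\big)+\frac{\sin^4\pi u}{10}\Big)+\frac{16\alpha}5\zeta^3 .
\]
For large $M$, this has the sign of $v$ when $0<|v|\leq v_0$. For large $M$ we also have $H(u,\pm v_0)>0$ on $[u_0,0]$. The fixed points are therefore a non-degenerate saddle $(u_0,0)$, a centre $(u_1,0)$, and the origin. The set
\[
\mathcal I=\{u_0<u<0,\ |v|<v_0,\ H<0\}
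\]
is an invariant disc with $H=0$ on its boundary. Its closure contains all three fixed points.

The circle $\Sigma=\{v=1/2\}$ is a closed transversal, and the return map is the rotation by $\pm\alpha$. The orbits meeting $\Sigma$ thus form an ergodic component $\M$. We claim that $\M=\T^2\setminus\overline{\mathcal I}$ up to a null set.

Indeed, almost every orbit that misses $\Sigma$ is recurrent and lies in an annulus, so it is periodic. It is contractible, because $dH$ has period $1$ around the annulus. If it lay outside $\overline{\mathcal I}$, it would enclose either all the fixed points or none of them. In both cases the enclosed indices would sum to $0$, which is impossible for a closed orbit. This proves the claim.

Proposition \ref{prop:red} applies with this transversal. The saddle and the origin both lie on the level $H=0$, so $D\subset\{0\}$.

\subsection{The exponents}
For small $h>0$, the integrals $\int_0^h\varphi$ and $\int_{-h}^0\varphi$ are proportional to the areas of $\M\cap\{0<H<h\}$ and $\M\cap\{-h<H<0\}$. Here $H$ is taken modulo $1$ on the annulus $|v|<1/2$. Outside a neighbourhood of the origin, both areas are $O(h|\log h|)$.

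Near the origin $H(u,v)\geq P(u)$, so there the set $\{H<0\}$ lies in $\mathcal I$. Hence $\int_{-h}^0\varphi=O(h|\log h|)$.

The set $\{H>0\}$ near the origin lies in $\M$, up to a null set. As $r\to0$,
\[
r^{-1}H(r^{1/3}u,r^{1/6}v)\longrightarrow\tfrac{2\pi^2}3u^3+M\pi^6v^6
\]
in $C^1$ on compact sets, and the limit has no critical point except the origin. Consider the shell $r\leq|u|^3+v^6\leq2r$. The area of $\{0<H<h\}$ in it is $\lesssim r^{1/2}\min\{1,h/r\}$. When $r$ is a small fixed multiple of $h$, this area is $\gtrsim h^{1/2}$. Summing over dyadic $r$ gives $\int_0^h\varphi\asymp h^{1/2}$.

Thus $D=\{0\}$, $\gamma=1/2$ and $\gamma^-=0$. By \eqref{eq:rho}, $\rho=1/2$. Condition \eqref{DC} holds because $\alpha$ is of Roth type. Theorem \ref{T3} and Proposition \ref{prop:red}(2) give the stated decay, which implies mixing on $\M$. Theorem \ref{A} then gives $\beta^*=1/2$. \qed

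\end{document}
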